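\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Kb}{\overline K}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Hilbert irreducibility at torsion points]{Hilbert irreducibility at torsion points: Zannier's conjecture for elliptic curves and CM abelian varieties}
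\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field $K$. Zannier conjectured that the torsion points of $A$ which lift to $K(A_{\tor})$-points of a given ramified cover are not Zariski dense. We prove this for all elliptic curves, all CM abelian varieties, and all abelian varieties with at least one place of supersingular reduction. For arbitrary $A$ we prove that these torsion points have density zero. In particular every abelian variety has the weak Hilbert property over its own torsion field.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a nonzero abelian variety over a number field $K$. Let $A_{\tor}$ be the torsion subgroup of $A(\Kb)$ and let $L=K(A_{\tor})$. A \emph{cover} is a finite surjective morphism $\pi\colon Y\to A$ with $Y$ normal and geometrically integral. Put
\[
\Sigma(\pi)=\pi(Y(L))\cap A_{\tor}.
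\]

\begin{conj}[Zannier {\cite[\S2]{Za}}]
If $\pi$ is ramified, then $\Sigma(\pi)$ is not Zariski dense in $A$.
\end{conj}

Zannier's formulation is that a dominant rational map of finite degree with $\Sigma(\pi)$ dense is birational to an isogeny. The two forms are equivalent by normalization and the Serre--Lang theorem.

\subsection*{Previous results}
The analogue for $\mathbb G_m^r$ is the cyclotomic Hilbert irreducibility theorem of Dvornicich and Zannier \cite{DZ}. Zannier points out that its proof does not carry over even to elliptic curves, and that the conjecture implies Manin--Mumford for curves. Weaker substitutes suffice for Hilbert irreducibility on abelian varieties over number fields \cite{Za,CDJLZ}.

A smooth proper variety $X$ over $L$ has the \emph{weak Hilbert property} if $X(L)\setminus\bigcup\pi_i(Y_i(L))$ is Zariski dense for every finite family of ramified covers $\pi_i\colon Y_i\to X$ over $L$. It has the \emph{Hilbert property} if this holds for every finite family of covers of degree $>1$. Bary-Soroker, Fehm and Petersen \cite{BFP} proved that an elliptic curve over $\Q$ has the weak Hilbert property over the torsion field of any abelian variety over $\Q$. They present this as a partial result towards the conjecture, and they ask whether $E/\Q$ has the Hilbert property over $\Q(E_{\tor})$. To my knowledge the conjecture itself was not known for any abelian variety.

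\subsection*{New results}
Consider the following condition.
\begin{itemize}
\item[(Fr)] After a finite extension of $K$, there is a place of good reduction at which the Frobenius endomorphism is the reduction of an element of $\End(A)\otimes\Q$.
\end{itemize}
It holds if $A$ has complex multiplication. It also holds if $A$ has potentially good supersingular reduction at a single place, since a power of Frobenius is then an integer. It passes to isogeny factors, since Frobenius is central.

\begin{mainthm}\label{A}
Zannier's conjecture holds
\begin{enumerate}
\item[(a)] for every elliptic curve over every number field;
\item[(b)] for every abelian variety satisfying \textup{(Fr)}.
\end{enumerate}
\end{mainthm}

The \emph{density} of a subset of $A_{\tor}$ is the limit, as $X\to\infty$, of its proportion among the points of order at most $X$.

\begin{mainthm}\label{B}
Let $\pi$ be a ramified cover of any abelian variety over a number field.
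\begin{enumerate}
\item[(a)] $\Sigma(\pi)$ has density zero.
\item[(b)] For every finite set $S$ of primes, the points of $\Sigma(\pi)$ whose order has all its prime factors in $S$ are not Zariski dense.
\end{enumerate}
\end{mainthm}

\begin{maincor}\label{C}
\begin{enumerate}
\item[(a)] Suppose $\pi$ has no nontrivial \'etale subcover over $\Kb$. Then $\pi^{-1}(t)$ is irreducible over $L$ for a set of torsion points $t$ of density one. In the cases of Theorem~\ref{A}, this holds for all torsion points outside a proper closed subset.
\item[(b)] Every abelian variety $A$ over a number field $K$ has the weak Hilbert property over $K(A_{\tor})$.
\item[(c)] An elliptic curve $E/\Q$ with no rational isogeny of prime degree has the Hilbert property over $\Q(E_{\tor})$.
\end{enumerate}
\end{maincor}

For example, if $f\in K(E)$ has a zero of odd order, then $f(t)$ is a square in $K(E_{\tor})$ for only finitely many torsion points $t$.

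We do not prove the whole conjecture. When $\dim A\ge2$ and (Fr) fails, we obtain only Theorem~\ref{B}.

\subsection*{Method}
The starting point is the idea behind Larsen's theorem \cite{La} that $A(L)$ is free modulo torsion. Homotheties are central in $\Gal(L/K)$, and a central element kills cocycles. Larsen applies this to the Kummer cocycle of a point. In \S\ref{s:hom} we apply it to the non-abelian cocycle given by a fibre of a ramified cover. This turns a lift of $t$ defined over $L$ into a lift to another ramified cover defined over $K(t)$.

In \S\S\ref{s:bounded}--\ref{s:density}, centrality spreads a local congruence over a whole Galois orbit, as in \cite{AZ,Ha}. We play this against non-archimedean equidistribution, as Looper and Ferraguti--Pagano do in dynamics (see \cite{FP}). We also use Sen's theorem, applied to heights in \cite{CT}, and Buium's $p$-derivations \cite{Bu}.

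Elliptic curves over number fields with a real place satisfy (Fr) by \cite{El}, but this is not known in general. The remaining curves are treated in \S\ref{s:hodge} by a different argument, based on the arithmetic Hodge index theorem.

\section{Notation and a transfer lemma}

Write $g=\dim A$ and $d=\deg\pi$. Let $B\subset A$ be the branch locus, which is a reduced divisor by purity, and let $\Stab(B)=\{a:B+a=B\}$. A sequence is \emph{generic} if every proper closed subset contains only finitely many of its terms. Every Zariski dense subset of $A(\Kb)$ contains a generic sequence. We pass to subsequences and to finite extensions of $K$ without changing notation.

Fix a symmetric ample line bundle $H$, and put $\deg D=D\cdot H^{g-1}$. An \emph{affine isogeny} $\theta\colon A\to A$ is an isogeny followed by a translation. It is \'etale, so $\theta^*B$ is reduced. By the projection formula,
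\begin{equation}\label{deg}
\theta^*H\equiv mH\quad\Longrightarrow\quad\deg\theta^{-1}(B)=m\deg B.
\end{equation}

Fix an embedding $\iota\colon\Kb\to\C_p$. The canonical metric on $H$ gives a probability measure $\mu_A$ on the Berkovich space $A^{\an}$ over $\C_p$. It gives no mass to proper closed subvarieties \cite{CLT}. So its support contains a point that lies on none of the countably many proper subvarieties defined over $\Kb$. Represent such a point by $x\in A(\Omega)$, where $\Omega\supset\C_p$ is complete and algebraically closed. At a place of good reduction $\mu_A$ is the Dirac mass at the Gauss point, so $x$ induces the Gauss valuation on $\Kb(A)$.

Let $\Pi$ be the absolute Galois group of $\Kb(x)\cong\Kb(A)$. For an affine isogeny $\theta$, it acts on $\pi^{-1}(\theta x)\subset Y(\Omega)$, which is the geometric generic fibre of $\theta^*Y$. An inertia group over a prime divisor $D$ acts nontrivially on this set exactly when $D\subset\theta^{-1}(B)$.

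\begin{lemma}\label{transfer}
Let $(t_n)$ be a generic sequence of torsion points, and let $\theta_i$ be finitely many affine isogenies. Let $w_n=(y_{n,i})_i$, where $y_{n,i}\in Y(\Kb)$ lies above $\theta_i(t_n)$. Let $K'/K$ be finite. There is a $\Pi$-orbit $\cO\subset\prod_i\pi^{-1}(\theta_ix)$ with the following property.

Let $\phi_1,\dots,\phi_m$ be polynomials over $\Kb$ in functions $u(y_i)$ with $u\in K(Y)$, and let $C\subset\mathbb R^m$ be closed. If $(|\phi_k(\tau w_n)|)_k\in C$ for all large $n$ and all $\tau\in G_{K'}$, then $(|\phi_k(w)|)_k\in C$ for all $w\in\cO$.
\end{lemma}

\begin{proof}
We may assume that all $(t_n,w_n)$ lie on one irreducible component $W$ of $\{(t,(y_i)):\pi(y_i)=\theta_i(t)\}$, and that $W$ is defined over $K'$. The projection $f\colon W\to A$ is finite and surjective, and our sequence is generic in $W$. The fibre $\cO=f^{-1}(x)$ is a single $\Pi$-orbit.

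The bundle $f^*H$ is ample and its pulled-back adelic metric is semipositive. Both $W$ and our points have height zero. By Yuan's theorem \cite[Theorem 3.1]{Yu}, their $G_{K'}$-orbits equidistribute in $W^{\an}$ to the probability measure $\mu_W$ proportional to $c_1(f^*\overline H)^g$.

We claim that $\operatorname{supp}\mu_W=f^{-1}(\operatorname{supp}\mu_A)$. On a Galois closure of $W\to A$, the corresponding measure is invariant under the covering group, and it pushes forward to $\mu_W$ and to $\mu_A$. The covering group is transitive on the fibres over $A^{\an}$, which gives the claim.

The set where the $\phi_k$ are regular and $(|\phi_k|)_k\notin C$ is open in $W^{\an}$. It misses the Galois orbits for large $n$, so it has measure zero and misses $\operatorname{supp}\mu_W$. The points of $\cO$ lie in this support and are generic over $\Kb$.
\end{proof}

\section{Descent by homotheties}\label{s:hom}

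Fix an abelian variety $\cA$ over $K$. In this section $L=K(\cA_{\tor})$. We use Serre's theorem \cite[Th\'eor\`eme 3]{Wi}: there is $c\ge1$ such that every $c$-th power in $\widehat\Z^\times$ is the action on $\cA_{\tor}$ of an element of $\Gal(L/K)$. Such elements are central.

A \emph{counterexample} consists of the following data over a finite extension of $K$:
\begin{itemize}
\item an abelian variety $A$ isogenous to an abelian subvariety of $\cA$;
\item a ramified cover $\pi\colon Y\to A$;
\item points $y_n\in Y(L)$ such that $t_n=\pi(y_n)$ is a generic sequence of torsion points.
\end{itemize}
It has \emph{finite support} if only finitely many primes divide the orders of the $t_n$. It is \emph{reduced} if
\begin{enumerate}
\item[(i)] $\Stab(B)$ is finite;
\item[(ii)] $y_n\in Y(K(t_n))$ for all $n$;
\item[(iii)] $\pi$ has no proper nontrivial intermediate cover over $\Kb$.
\end{enumerate}

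\begin{prop}\label{reduce}
If there is a counterexample, there is a reduced one. The same holds for counterexamples of finite support.
\end{prop}

\begin{proof}
We only replace the $t_n$ by preimages under a fixed isogeny or images under a fixed homomorphism, so finite support is preserved. Take $\dim A$ minimal.

\emph{Step 1: every counterexample of this dimension satisfies} (i).
Suppose $A_0=\Stab(B)^0\ne0$, and let $A_1$ be a complementary abelian subvariety. Define the isogeny $\psi\colon A_0\times A_1\to A$ by $\psi(a,b)=d!\,a+b$. Then $\psi^{-1}(B)=A_0\times B_1$ for a divisor $B_1$. The fundamental group of the complement is $\pi_1(A_0)\times\pi_1(A_1\setminus B_1)$, and the first factor acts trivially on the fibres of $\psi^*Y$.

Hence $\psi^*Y=\coprod_j A_0\times Y_j$ for covers $Y_j\to A_1$. Each $Y_j\to A_1$ is ramified, since $A_0\times Y_j\to Y$ is \'etale and surjective. Preimages of the $t_n$ under $\psi$ are torsion, hence $L$-rational. So some $Y_j\to A_1$ gives a counterexample of smaller dimension, a contradiction.

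\emph{Step 2: either} (ii) \emph{can be achieved or $\pi$ can be taken Galois.}
Let $Z\to A$ be the Galois closure, with $Z$ and its covering group defined over $K$. Choose $z_n\in Z$ above $y_n$. For $t_n\notin B$, the action on $z_n$ defines a homomorphism from $G_{K(t_n)}$ to the covering group. We may assume that its image $D$, and the image $\Delta\trianglelefteq D$ of $G_L$, do not depend on $n$. Since $y_n$ is $L$-rational, $Z/\Delta$ dominates $Y$. So $Z/\Delta$ is ramified over $A$.

The image of $z_n$ in $Z/D$ is $K(t_n)$-rational. If $Z/D\to A$ is ramified, we have achieved (ii). Otherwise $Z/D\to A$ is an isogeny for a suitable origin, and $Z/\Delta\to Z/D$ is a Galois counterexample.

\emph{Step 3: the Galois case.}
Let $\pi$ be Galois with group $\Gamma$, defined over $K$. We first find central elements $\sigma_n\in\Gal(L/K)$ and one affine isogeny $\theta$ such that
\begin{equation}\label{theta}
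\sigma_nt_n=\theta(t_n),\qquad\theta^{-1}(B)\not\subset B.
\end{equation}

If the $2$-primary parts of the $t_n$ have bounded order, assume they all equal $t_0$. Let $\sigma_n$ act by $1$ on the $2$-primary torsion and by $2^c$ on the odd torsion. Take $\theta(t)=2^c(t-t_0)+t_0$ and use \eqref{deg}.

Otherwise assume that the $2$-primary parts have orders $2^{k_n}\to\infty$. Fix $i$ with $2^i>\#\Stab(B)$. Let $\sigma_n$ act by $1+2^{k_n-i}$ on the $2$-primary torsion and by $1$ on the odd torsion. This scalar is a $c$-th power for large $n$. The point $\sigma_nt_n-t_n$ has order $2^i$, so we may assume it is a constant $b\notin\Stab(B)$. Take $\theta(t)=t+b$.

Now let $W$ be the normalization of
\[
\{(y,y')\in Y\times Y:\pi(y')=\theta(\pi(y))\}/\Gamma,
\]
with $\Gamma$ acting diagonally. It maps to $A$ through $\pi(y)$. Let $\tau\in\Gal(L/K(t_n))$. Then $\tau y_n=\gamma y_n$ for some $\gamma\in\Gamma$, and centrality gives
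\[
\tau(\sigma_ny_n)=\sigma_n(\tau y_n)=\gamma(\sigma_ny_n).
\]
So for large $n$ the class of $(y_n,\sigma_ny_n)$ is a $K(t_n)$-point of $W$ above $t_n$.

Take a generator of inertia over a component of $\theta^{-1}(B)$ that is not contained in $B$. It fixes every first coordinate $y$. It moves every second coordinate $y'$, because it acts nontrivially and commutes with the simply transitive action of $\Gamma$. So it has no fixed point in the generic fibre of $W$. Thus every component of $W$ is ramified over $A$, and one of them satisfies (ii).

\emph{Step 4.}
Refine $\pi$ to a maximal chain of covers $Y=Y_r\to\dots\to Y_0=A$. Let $Y_i\to Y_{i-1}$ be the ramified step with $i$ least. Then $Y_{i-1}\to A$ is an isogeny for a suitable origin. The images of $y_n$ in $Y_i$ and in $Y_{i-1}$ both generate $K(t_n)$. So $Y_i\to Y_{i-1}$ satisfies (ii) and (iii). It satisfies (i) by Step 1.
\end{proof}

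\section{Primary parts are bounded}\label{s:bounded}

\begin{prop}\label{bounded}
In a reduced counterexample, for every prime $p$, the $p$-primary parts of the $t_n$ have bounded order.
\end{prop}

A generic sequence takes infinitely many values. So this and Proposition~\ref{reduce} prove Theorem~\ref{B}(b).

\begin{proof}
We may assume that $A$ is semistable. Suppose the $p$-primary part of $t_n$ is $p^{-k_n}\xi_n$ modulo the Tate module $T_p$, with $\xi_n\in T_p\setminus pT_p$ and $k_n\to\infty$. We may assume $\xi_n\to\xi\ne0$.

\emph{Step 1: choice of a place.}
Let $V_0\subset T_p\otimes\Q$ consist of the vectors fixed by an open subgroup of every inertia group above $p$. This subspace is $G_K$-stable. A power of the character $\det V_0$ is unramified everywhere, so $\det V_0$ has finite order. Frobenius eigenvalues at good places prime to $p$ have complex absolute value $>1$, so $V_0=0$.

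We can therefore choose $\iota$ so that the image $I\subset\GL(T_p)$ of its inertia group satisfies $\operatorname{Lie}(I)\xi\ne0$. Let $F$ be the completed maximal unramified extension of the corresponding completion of $K$, so that $G_F$ is the inertia group. Let $v_F$ be its normalized valuation and put $e=v_F(p)$. Put $I(m)=I\cap(1+p^m\End T_p)$. Sen's theorem \cite{Sen} gives a constant $c$ such that, in the upper numbering,
\[
I^{em+c}\subset I(m)\subset I^{em-c}\qquad(m\gg0).
\]
Choose $X\in\operatorname{Lie}(I)\cap\End T_p$ and $j_0\ge1$ with $X\xi\notin p^{j_0}T_p$. For large $n$, the element $\exp(p^{k_n-j_0}X)\in I(k_n-j_0)$ moves the $p$-primary part of $t_n$.

\emph{Step 2: a small trace.}
Fix a large $j$, and put
\[
\nu_n=e(k_n-j)+c,\qquad\nu_n'=e(k_n-j_0)-c,\qquad K'=K(A[p^j]).
\]
For large $n$ the group $G_F^{\nu_n}$ lies in wild inertia. By semistability it fixes the torsion prime to $p$. Its image in $I$ lies in $I(k_n-j)$. This has two consequences.

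First, the $G_F^{\nu_n}$-orbit of $t_n$ is $t_n+\Lambda$ for a subset $\Lambda\subset A[p^j]$ containing $0$. We may assume $\Lambda$ is independent of $n$. Second, $G_F^{\nu_n}$ commutes with $G_{K'}$ on the conjugates of $t_n$, because matrices congruent to $1$ modulo $p^{k_n-j}$ and modulo $p^j$ commute modulo $p^{k_n}$.

Let $\tau\in G_{K'}$. Put $F_1=F(\tau t_n)$, and let $F_0\subset F_1$ be the subfield fixed by $G_F^{\nu_n}$. The conductor--discriminant formula gives
\[
v_F(\mathfrak D_{F_i/F})=\int_{-1}^\infty\Bigl(1-\frac1{o_i(\nu)}\Bigr)d\nu,
\]
where $o_i(\nu)$ is the size of the $G_F^\nu$-orbits on the $F$-embeddings of $F_i$. We have $o_0\le o_1$ everywhere. On $[\nu_n,\nu_n']$ we have $o_0=1$, while $o_1\ge2$ by Step 1 and the commutation just noted. Hence
\[
v_F(\mathfrak D_{F_1/F_0})\ge\tfrac12e(j-j_0)-c.
\]
Also $v_F(\Tr_{F_1/F_0}z)\ge v_F(z)+v_F(\mathfrak D_{F_1/F_0})-1$ by \cite[III, Proposition 7]{LF}. So $|\Tr_{F_1/F_0}z|\le\varepsilon_j|z|$, where $\varepsilon_j$ is independent of $n$ and $\tau$, and $\varepsilon_j\to0$ as $j\to\infty$.

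By (ii), for each $a\in\Lambda$ there is a unique conjugate $y_{n,a}$ of $y_n$ above $t_n+a$. For $u\in K(Y)$ we have $\sum_{a\in\Lambda}u(\tau y_{n,a})=\Tr_{F_1/F_0}u(\tau y_n)$. Lemma~\ref{transfer} gives a $\Pi$-orbit $\cO\subset\prod_{a\in\Lambda}\pi^{-1}(x+a)$ with
\begin{equation}\label{trace}
\Bigl|\sum_{a\in\Lambda}u(y_a)\Bigr|\le\varepsilon_j|u(y_0)|
\qquad\text{for all }(y_a)\in\cO,\ u\in K(Y).
\end{equation}
The point $x$ does not depend on $j$.

\emph{Step 3: monodromy.}
Let $B_1,\dots,B_r$ be the components of $B$. By (iii), $\Pi$ acts primitively on $\pi^{-1}(x)$. So for each $i$ the normal subgroup generated by the inertia groups over $B_i$ is transitive. It therefore fixes no point, and no nonzero formal sum of degree zero, in this fibre.

Fix $y^*\in\pi^{-1}(x)$. Inductively we can choose inertia elements $\gamma_i$ over $B_i$ such that
\[
R[y^*]\ne0,\qquad\text{where }R=(\gamma_r-1)\cdots(\gamma_1-1)\in\Z[\Pi].
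\]
If $a\notin\Stab(B)$, some $B_i$ is not contained in $B-a$. Then $\gamma_i$ acts trivially on $\pi^{-1}(x+a)$, so $R$ kills every point of that fibre.

Choose $(y_a)\in\cO$ with $y_0=y^*$, and put
\[
\zeta_j=\sum_{a\in\Lambda}R[y_a]=\sum_{a\in\Lambda\cap\Stab(B)}R[y_a].
\]
This formal sum is nonzero, because its part above $x$ is $R[y^*]$. By (i), it lies in a finite set independent of $j$. By \eqref{trace},
\[
|u(\zeta_j)|\le\varepsilon_j\max_{y\in\pi^{-1}(x)}|u(y)|.
\]
Letting $j\to\infty$, we obtain a nonzero formal sum $\zeta$ with $u(\zeta)=0$ for all $u\in K(Y)$. The points of $\zeta$ define distinct field embeddings $K(Y)\to\Omega$. This contradicts Dedekind's theorem on the independence of characters.
\end{proof}

\section{Proof of Theorem \ref{A}(b)}\label{s:frob}

Suppose there is a reduced counterexample on which (Fr) holds. Let $\iota$ induce the place in question. Let $p$ be its residue characteristic, $q$ the size of its residue field, $\varpi\in K$ a uniformizer, and $\alpha\in\End(A)\otimes\Q$ the lift of Frobenius. By Proposition~\ref{bounded}, after extending $K$ and adjusting these data, we may assume that all $t_n$ have the same $p$-primary part $t_0\in A(K)$.

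Since $\alpha$ is integral over $\Z$, there is $m\ge1$ with $m\alpha^i\in\End(A)$ for all $i\ge0$. Write $t_n=t_0+mt_n'$ with $t'_n$ of order prime to $p$, and put $\theta_i=t_0+m\alpha^i$.

Let $M$ be the field generated over $K$ by the torsion of $A$ prime to $p$. It is unramified at $\iota$, and $y_n\in Y(M)$ by (ii). Let $\sigma\in\Gal(M/K)$ be the Frobenius element. On the divisible group of torsion points prime to $p$, the map $m\sigma$ is the $K$-endomorphism $m\alpha$. Hence $\sigma$ is central. Moreover $\sigma^it_n=\theta_i(t_n')$.

The map $\delta(z)=(\sigma z-z^q)/\varpi$ preserves the valuation ring of $M$. By induction,
\[
\delta^r(z)=\varpi^{-r}\sigma^rz+P_r(z,\sigma z,\dots,\sigma^{r-1}z)
\]
for a polynomial $P_r$ over $K$.

Choose a primitive element $u$ of $K(Y)/K(A)$, scaled so that $|u|<1$ on $\pi^{-1}(x)$. Every $\theta_r(x)$ induces the Gauss valuation on $K(A)$. So the $d$ values of $u$ on $\pi^{-1}(\theta_rx)$ have mutual distances at least some $c_0>0$ independent of $r$.

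Apply Lemma~\ref{transfer} to $(t'_n)$ and $w_n=(y_n,\sigma y_n,\dots,\sigma^ry_n)$. Since $\sigma$ is central, every conjugate of $w_n$ has the same form. It therefore satisfies the closed condition
\[
|u(y_0)|\ge1\quad\text{or}\quad
\bigl|\varpi^{-r}u(y_r)+P_r(u(y_0),\dots,u(y_{r-1}))\bigr|\le1
\]
on its coordinates $(y_0,\dots,y_r)$. So the second inequality holds on the orbit $\cO$.

We have $\theta_i^*H\equiv m^2q^iH$, as one checks on the reduction. Since $q^r>\sum_{i<r}q^i$, formula \eqref{deg} shows that some component of $\theta_r^{-1}(B)$ lies in no $\theta_i^{-1}(B)$ with $i<r$. A generator $\gamma$ of inertia there acts trivially on the first $r$ fibres and nontrivially on the last.

By (iii), $\pi$ has no nontrivial \'etale subcover. So $\theta_r^*Y$ is irreducible, and $\cO$ surjects onto the last fibre. Hence $\cO$ contains two points $w,\gamma w$ that differ exactly in the last coordinate. Subtracting the two inequalities gives $c_0\le|\varpi|^r$. This is false for large $r$. \qed

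\section{Proof of Theorem \ref{B}(a)}\label{s:density}

Here $\pi$ is any ramified cover and $L=K(A_{\tor})$. Let $u$ be a primitive element of $K(Y)/K(A)$. Let $p$ be a sufficiently large prime, and fix $\iota$. Then $A$ has good reduction, and the minimal polynomial of $u$ has integral coefficients and unit discriminant for the Gauss valuation.

Choose $\sigma$ in the inertia group whose mod $p$ cyclotomic character generates $\mathbb F_p^\times$. Let $A'=A/\Stab(B)$, a nonzero abelian variety. For large $p$, the map $A[p]\to A'[p]$ is surjective and $\sigma$ has determinant $\ne1$ on $A'[p]$. So
\[
U_p=\{t\in A[p]:\sigma t-t\in\Stab(B)\}
\]
is a proper subgroup of $A[p]$.

\begin{lemma}\label{levelone}
The points of $\Sigma(\pi)$ whose $p$-primary part lies in $A[p]\setminus U_p$ are not Zariski dense.
\end{lemma}

\begin{proof}
Otherwise take a generic sequence $t_n=\pi(y_n)$ of such points, with $y_n\in Y(L)$. We may assume $\sigma t_n-t_n$ is a constant $a\notin\Stab(B)$.

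Let $L'$ be the field generated over $K$ by the torsion prime to $p$. The group $\Gal(L/L')$ is a compact $p$-adic Lie group, so it has finitely many open subgroups of index at most $dp^{2g}$. The stabilizer of each $y_n$ is one of them. Thus all $y_n$ are defined over $M=L'(A[p^k])$ for a fixed $k$.

Since $\sigma$ fixes $L'$, it commutes on $M$ with $G_{K'}$, where $K'=K(A[p^k])$. The field $M$ has finite ramification index at $\iota$. So there is $c<1$ with
\[
|\sigma z-z|\le c\max(1,|z|)^2\qquad(z\in M).
\]
Apply Lemma~\ref{transfer} to $(y_n,\sigma y_n)$. We obtain an orbit $\cO\subset\pi^{-1}(x)\times\pi^{-1}(x+a)$ on which $|u(y)-u(y')|\le c$.

Some component of $B$ is not contained in $B-a$. Let $\gamma$ generate inertia there, and choose $(y,y')\in\cO$ with $\gamma y\ne y$. Then $(\gamma y,y')\in\cO$, so $|u(\gamma y)-u(y)|\le c<1$. This contradicts the fact that the discriminant is a unit.
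\end{proof}

Given $\varepsilon>0$, choose a finite set $S$ of such primes, all larger than $1/\varepsilon$, with
\[
\prod_{p\in S}(1-p^{-1}+p^{-2})<\varepsilon.
\]
The integers $N$ that no $p\in S$ divides exactly once then have density less than $\varepsilon$.

For any other $N$, Lemma~\ref{levelone} shows that $\Sigma(\pi)\cap A[N]$ lies in the union of a subgroup of $A[N]$ of index $>1/\varepsilon$ and a fixed proper closed subset of $A$. The latter contains $o(N^{2g})$ points of $A[N]$, since $A[N]$ equidistributes in $A(\C)$.

Summing over $N\le X$, at most $(2\varepsilon+o(1))X^{2g+1}$ points of $\Sigma(\pi)$ have order at most $X$. There are at least $N^{2g}/\zeta(2)$ torsion points of exact order $N$, so the density is zero. \qed

\section{Proof of Theorem \ref{A}(a)}\label{s:hodge}

\subsection{A form of the Hodge index theorem}
For a place $w$ of a number field $F$, let $|\cdot|_w$ extend the usual absolute value on $\Q$, and put $n_w=[F_w:\Q_w]/[F:\Q]$.

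A \emph{disc} in a curve over $\C_w$ is an analytic open subset $D$ with a coordinate $z$ identifying it with $\{|z|<r\}$. Its Green function is the positive function
\[
g_D(y,y')=\log\frac r{|z-z'|}\quad(w\nmid\infty),\qquad
g_D(y,y')=\log\frac{|r^2-z\overline{z'}|}{r|z-z'|}\quad(w\mid\infty).
\]
On the diagonal we delete the factor $|z-z'|$. Thus $g_D(y,y)$ equals $\log r$ in the first case and $\log((r^2-|z|^2)/r)$ in the second.

\begin{lemma}\label{hodge}
Let $C/F$ be a smooth projective geometrically connected curve. Let $Z=\sum c_i[y_i]$ have degree zero, with $c_i\in\Q$ and distinct $y_i\in C(F)$. Let $\partial_i$ be a nonzero $F$-rational tangent vector at $y_i$. For each $w$, take finitely many disjoint discs covering the $y_i$, whose coordinates satisfy $|dz(\partial_i)|_w=1$. Put
\[
e_w=\sum_D\ \sum_{y_i,y_j\in D}c_ic_j\,g_D(y_i,y_j).
\]
If $e_w=0$ for almost all $w$, then $\sum_wn_we_w\le0$.
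\end{lemma}

\begin{proof}
Normalize the Laplacian so that $\Delta(-\log|z|)=\delta_0$ near $0$; for finite $w$ see \cite{Th}. Let $p_w$ be a potential with $\Delta p_w=\sum c_i\delta_{y_i}$. N\'eron's local symbol, regularized by the $\partial_i$, is
\[
\langle Z,Z\rangle_w=\sum_ic_i\lim_{y\to y_i}\bigl(p_w(y)+c_i\log|z(y)-z(y_i)|\bigr).
\]
By N\'eron, Faltings and Hriljac, $\sum n_w\langle Z,Z\rangle_w$ is minus the N\'eron--Tate self-pairing of $Z$; see \cite{Gr}. So this sum is at most $0$, and it suffices to prove $e_w\le\langle Z,Z\rangle_w$.

By shrinking the discs and passing to the limit, we may assume that their coordinates extend past their boundaries. Let $G=\sum c_ig_D(\cdot,y_i)$, each term being extended by zero outside its disc. Then $\Delta G=\sum c_i\delta_{y_i}-\nu$, where $\nu=\sum c_i\nu_i$ and $\nu_i$ is the harmonic measure of $y_i$ on the boundary of its disc. For finite $w$, this is the Dirac mass at the Berkovich boundary point.

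The function $\varphi=p_w-G$ is continuous, is harmonic on the discs, and satisfies $\Delta\varphi=\nu$. Hence
\[
\langle Z,Z\rangle_w-e_w=\sum c_i\varphi(y_i)=\int\varphi\,d\nu=\int\varphi\,\Delta\varphi\ge0,
\]
since the last integral is a Dirichlet energy.
\end{proof}

\subsection{Discs on which the cover splits}
Suppose there is a reduced counterexample $\pi\colon Y\to E$ with $E$ an elliptic curve. By Theorem~\ref{A}(b), $E$ has no CM and is ordinary at every place of good reduction.

Fix an integral Weierstrass equation with abscissa $X$ and formal parameter $z$. Let $\partial$ be the invariant vector field with $dz(\partial)=1$ at the origin. For finite $w$, put $\dist_w(t,t')=|z(t-t')|_w$ if $t-t'$ lies in the formal group, and $\dist_w(t,t')=1$ otherwise. For $w\mid\infty$, use the flat metric with $|\partial|=1$. Open balls, of radius at most $1$ in the first case and of small radius in the second, are discs whose natural coordinate has derivative of absolute value $1$ along $\partial$. For finite $w$ we call balls of radius $1$ \emph{residue discs}.

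Let $u$ be a primitive element of $K(Y)/K(E)$, with minimal polynomial $Q$. Let $B'$ be a finite set containing $B$, the poles of the coefficients of $Q$, and the zeros of its discriminant. Put $b=\#B'$.

Fix $0<\eta\le1/2$ so that at every archimedean place a ball of radius $2\eta$ is an embedded disc, of area at most $1/(4b)$ times that of $E(\C)$. Let $f>0$ be one eighth of the least proportion of $E(\C)$ occupied by a ball of radius $\eta/2$ at these places.

\begin{lemma}\label{split}
There is a constant $C_0$ with the following property. Let $t\notin B'$ be a torsion point, and let $F\supset K(t,B')$ be a number field. There are radii $r_w(t)\in(0,1]$, almost all equal to $1$, such that $\pi$ splits over the disc of radius $r_w(t)$ about $t$, and
\[
\sum_wn_w\log r_w(t)\ge-C_0.
\]
Moreover, if $w$ lies above a sufficiently large prime, then $\pi$ splits over every residue disc that misses $B'$, and the sheets are distinguished by the reduction of $u$.
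\end{lemma}

\begin{proof}
Put $\delta_w=\min(1,\dist_w(t,B'))$. Up to a bounded error at the archimedean places,
\[
\log(1/\delta_w)\le\tfrac12\sum_{t'\in B'}\log^+|X(t-t')|_w.
\]
The heights of the $X(t-t')$ are bounded, because $t$ is torsion. So $\sum n_w\log(1/\delta_w)$ is bounded. For $w\mid\infty$ take $r_w(t)=\min(\eta,\delta_w)$.

Let $w$ be finite. On the disc of radius $\delta_w$ about $t$, the coefficients of $Q$ and the inverse of its discriminant are bounded by $M_w=c_w\delta_w^{-m}$. Here $m$ is fixed, and $c_w\ge1$ depends only on the prime below $w$ and equals $1$ for almost all primes. By Cauchy's estimate and Hensel's lemma, $Q$ splits on the disc of radius $r_w(t)=\delta_wM_w^{-m'}$, where $m'$ depends only on $d$. This gives the bound. The case $M_w=1$ gives the last assertion.
\end{proof}

\subsection{A section over the points of order $N$}
Choose $P>2$ so large that
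\[
\varepsilon:=(b+2)/P<f/10
\]
and the following conditions hold.
\begin{itemize}
\item Every prime $\ell>P$ is unramified in $K$, is of good reduction for $E$, and is large enough for Lemma~\ref{split}.
\item No torsion point in $B-B$ has order divisible by a prime $\ell>P$.
\item The image of $G_K$ in $\GL_2(\widehat\Z)$ contains $\prod_{\ell>P}\GL_2(\Z_\ell)$. This is possible by Serre's open image theorem \cite{Se}.
\end{itemize}
By Proposition~\ref{bounded}, we may assume that the sum $t_0$ of the $p$-primary parts of $t_n$ over $p\le P$ is constant. Replace $K$ by $K(t_0)$, and translate $\pi$, $B'$ and the $t_n$ by $-t_0$. This preserves $b$, $\eta$, $f$, Lemma~\ref{split} and the three conditions.

Now $t_n$ has order $N\to\infty$, and every prime factor of $N$ exceeds $P$. Below, $N$ is large and implied constants do not depend on $N$.

The set $T$ of points of exact order $N$ is a single $G_K$-orbit, and it misses $B'$. By (ii), there is a $G_K$-equivariant section $s\colon T\to Y(\Kb)$ of $\pi$. Put
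\[
Z_t=[s(t)]-\tfrac1d\pi^*[t]\quad(t\in T),\qquad Z_t=0\quad(t\in E[N]\setminus T).
\]
Let $F\supset K$ be a number field over which $E[N]$, $B'$ and $\pi^{-1}(T)$ are pointwise rational.

Suppose $\pi$ splits over a disc $D$. For $t,t'\in D\cap E[N]$, view $Z_t$ and $Z_{t'}$ as vectors indexed by the sheets, and let $\kappa_D(t,t')$ be their scalar product. For $t,t'\in T$, it equals $1-1/d$ if $s(t)$ and $s(t')$ lie on the same sheet, and $-1/d$ otherwise. Put $\beta=(1-1/d)^2>0$. A product of two values of $\kappa$ has absolute value at most $\beta$.

\subsection{The energy}
Let $a,c\in E[N]$. Put $T_a=T\cap(T-a)$, and for $t\in T_a$ put $\rho_w(t)=\min(r_w(t),r_w(t+a))$. At each place of $F$ we cover $T_a$ by disjoint discs $D$ such that $\pi$ splits over $D$ and over $D+a$.

\emph{Finite $w\nmid N$.} Use the disc of radius $\rho_w(t)$ about each $t\in T_a$. These are disjoint, since the formal group has no $N$-torsion.

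\emph{$w\mid\ell\mid N$.} Use the residue disc of $t$ if neither it nor its translate by $a$ meets $B'$. Otherwise use the disc of radius $\rho_w(t)/\ell$ about $t$. These are disjoint, since distinct torsion points are at distance at least $\ell^{-1/(\ell-1)}$.

\emph{$w\mid\infty$.} Choose $R_w\in[\eta,2\eta]$ that differs by at least $\eta/(4N^2)$ from $\dist_w(t,0)$ for every $t\in E[N]$. Let $D_c$ be the disc of radius $R_w$ about $c$. Call $c$ \emph{remote} if $\dist_w(c,B')>2\eta$. If $c$ and $c+a$ are both remote, use $D_c$. About each $t\in T_a$ not yet covered, use the disc of radius
\[
\min\bigl(\rho_w(t),\ \eta/N,\ \dist_w(t,\partial D_c)\bigr).
\]

With these discs, define
\[
\cE(a,c)=\sum_wn_w\sum_D\ \sum_{t,t'\in D\cap T_a}
g_D(t,t')\,\kappa_D(t,t')\,\kappa_{D+a}(t+a,t'+a),
\]
and let $\cE=N^{-6}\sum_{a,c\in E[N]}\cE(a,c)$. We prove incompatible upper and lower bounds for $\cE$.

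\subsection{The upper bound}
Let $a\ne0$. Then $B$ and $B-a$ are disjoint, so the curve
\[
C_a=\{(y,y')\in Y\times Y:\pi(y')=\pi(y)+a\}
\]
is smooth. It is also geometrically connected. Indeed, by (iii), inertia over $B$ generates a group that is transitive on the first coordinate and trivial on the second. Inertia over $B-a$ does the reverse.

Apply Lemma~\ref{hodge} to the degree zero divisor $\sum_{t\in T_a}Z_t\times Z_{t+a}$ on $C_a$. As tangent vectors use the lifts of $\partial$, and as discs use the $d^2$ sheets above each of our discs. The result is $\cE(a,c)\le0$.

For $a=0$ we estimate trivially. The diagonal terms are at most $0$. The other terms at finite places total at most $N^2\log N$, by \eqref{mu} below. At each archimedean place they total $O(N^4)$, since the logarithmic singularity of $g_D$ is integrable. So $\cE(0,c)\le O(N^4)$, and
\begin{equation}\label{upper}
\cE\le O(1).
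\end{equation}

\subsection{The lower bound}
We split $\cE$ into three parts. Probabilities refer to independent uniform $t,a,c\in E[N]$.

\emph{Archimedean terms with $t\ne t'$.}
These come only from the discs $D_c$. For $h,h'\in D_0\cap E[N]$, put $\kappa_c(h,h')=\kappa_{D_c}(c+h,c+h')$ if $c$ is remote, and $\kappa_c(h,h')=0$ otherwise. The points $c$ and $c+a$ run independently over $E[N]$. So the sum of these terms at $w$, over all $a$ and $c$, is
\[
\sum_{h\ne h'}g_{D_0}(h,h')\Bigl(\sum_c\kappa_c(h,h')\Bigr)^2\ge0.
\]

\emph{Finite terms with $t\ne t'$.}
These come only from the residue discs at places $w\mid\ell$, where $\ell^k$ exactly divides $N$ and $k\ge1$. Let $\mu$ be the intersection of $E[N]$ with the formal group. The reduction is ordinary, so the formal group becomes $\widehat{\mathbb G}_m$ over the completed maximal unramified extension. Hence $\mu\cong\mu_{\ell^k}$ as an inertia module, and
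\begin{equation}\label{mu}
\sum_{0\ne h\in\mu}-\log|z(h)|_w=k\log\ell.
\end{equation}

Since $\ell$ is odd and unramified in $K$, some $\sigma$ in the inertia subgroup of $G_K$ acts on $\mu$ by a primitive root $\lambda$ modulo $\ell^k$. It acts on each coset of $\mu$ by an affine map with multiplier $\lambda$. As $\lambda-1$ is a unit, this map has a fixed point. So it has an orbit that contains a proportion $1-1/\ell$ of the coset.

Call $t\in E[N]$ \emph{regular} if it lies in this large orbit, it lies in $T$, and its residue disc misses $B'$. There are at least $\ell$ cosets of $\mu$. So these three conditions fail with probability at most $1/\ell$, $\sum_{p>P}p^{-2}$ and $b/\ell$, respectively. The total is at most $\varepsilon$.

If $t,t'$ are regular and lie in the same coset, then $s(t')=\sigma^is(t)$ for some $i$. So $u(s(t))$ and $u(s(t'))$ have the same reduction, and $s(t),s(t')$ lie on the same sheet.

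Fix $0\ne h\in\mu$. With probability at least $1-4\varepsilon$, the four points $t$, $t+h$, $t+a$, $t+a+h$ are all regular. The coefficient of $-\log|z(h)|_w$ in the term indexed by $(t,t+h)$ is then $\beta$. In all other cases it is at least $-\beta$. By \eqref{mu}, these terms contribute to $\cE$ at least
\[
\beta(1-8\varepsilon)\log N.
\]

\emph{Terms with $t=t'$.}
Each has coefficient $\beta$. We bound $g_D(t,t)$ from below by $\log\rho_w(t)$ minus an extra loss. By Lemma~\ref{split}, $\sum n_w\log\rho_w(t)\ge-2C_0$. At finite $w\nmid N$ there is no extra loss.

At $w\mid\ell\mid N$ the loss is $\log\ell$, and it occurs with probability at most $2b/\ell\le2\varepsilon$. The expected total is at most $2\varepsilon\log N$.

At $w\mid\infty$, the value $g_D(t,t)$ is at least the logarithm of the distance from $t$ to the boundary of its disc. So the loss is at most $\log N+O(1)$, unless $t$ is within $1/N$ of $\partial D_c$. That event has probability $O(1/N)$, and the loss is then at most $2\log N+O(1)$, by the choice of $R_w$.

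If $c$ and $c+a$ are remote and $\dist_w(t,c)<\eta/2$, the loss is only $O(1)$. The points $c$, $c+a$, $t-c$ are independent, and $E[N]$ equidistributes in $E(\C)$. So this event has probability at least $f$ for large $N$. The diagonal terms therefore contribute to $\cE$ at least
\[
-\beta(1-f+2\varepsilon)\log N-O(1).
\]

Adding the three parts gives
\[
\cE\ge\beta(f-10\varepsilon)\log N-O(1).
\]
Since $f>10\varepsilon$ and $N\to\infty$, this contradicts \eqref{upper}. \qed

\section{Proof of Corollary \ref{C}}

(a) We follow the deduction for tori in \cite[Theorem 2.1]{Za}. Extend $K$ so that the Galois closure $Z\to A$ and its group $\Gamma$ are defined over $K$. For a torsion point $t\notin B$, let $\Delta_t\subset\Gamma$ be the image of $G_L$ attached to a point of $Z$ above $t$. Then $t$ lifts to $(Z/\Delta_t)(L)$.

Apply Theorem~\ref{B}(a), or Theorem~\ref{A}, to the finitely many ramified quotients of $Z$. Outside the resulting exceptional set, $Z/\Delta_t\to A$ is \'etale. So $\Delta_t$ contains the normal subgroup generated by all geometric inertia groups. That subgroup is transitive on the fibre of $\pi$, because $\pi$ has no nontrivial \'etale subcover.

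(b) Finitely many covers over $L$ descend to a number field $K'$ with $K\subset K'\subset L$, and $K'(A_{\tor})=L$. By Theorem~\ref{B}(a), the torsion points that lift to none of them have density one. They are therefore Zariski dense. (Allowing normal integral covers that are not geometrically integral changes nothing, since these have no $L$-points.)

(c) By Larsen \cite[Theorem 3.1 and the closing remark]{La}, $E(L)/E_{\tor}$ is free of infinite rank. So $\ell E(L)$ has infinite index in $E(L)$ for every prime $\ell$.

For a line $C\subset E[\ell]$, let $M_C\subset E(L)$ consist of the points whose Kummer homomorphism $G_L\to E[\ell]$ takes values in $C$. This subgroup contains $E_{\tor}$. By hypothesis some $\tau\in G_\Q$ moves $C$, and then $M_C\cap\tau M_C=\ell E(L)$. Hence $M_C$ has infinite index.

Take finitely many covers of $E$ over $L$ of degree $>1$. An \'etale one with an $L$-point is a translate of an isogeny. That isogeny factors through the dual of some $E\to E/C$, so the image of its $L$-points lies in a coset of $M_C$. By Neumann's lemma, finitely many cosets of subgroups of infinite index do not cover a group. So there is $P_0\in E(L)$ such that no point of $P_0+E_{\tor}$ lifts to any of the \'etale covers. Now apply the argument of (b) to the ramified covers translated by $-P_0$. \qed

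\end{document}
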